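\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem*{theoremA}{Theorem}
\theoremstyle{definition}
\newtheorem{sub}[equation]{}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\gM}{\mathfrak{M}}
\newcommand{\gN}{\mathfrak{N}}
\newcommand{\gS}{\mathfrak{S}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\Ainf}{A_{\operatorname{inf}}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Ind}{Ind}
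\DeclareMathOperator{\Spec}{Spec}

\title[Components of crystalline deformation rings]{The irreducible components of crystalline deformation rings in weights at most $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine the irreducible components of the crystalline deformation ring of a semisimple mod $p$ representation of $G_K$, of any dimension, when $K/\Q_p$ is unramified and the Hodge--Tate weights lie in $[0,p]$. The same is done for arbitrary $K$ and pseudo-Barsotti--Tate Hodge types. Every component contains a direct sum of inductions of characters, and the components are in bijection with the ``greedy'' base $p$ expansions of the inertial characters. In particular we prove a conjecture of Bartlett. No genericity or cyclotomic-freeness is assumed, and $p=2$ is allowed.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

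Fix a finite extension $K/\Q_p$ with residue field $k$, and a $d$-dimensional representation $V_\F$ of $G_K$ over a finite field $\F$ of characteristic $p$. The crystalline lifts of $V_\F$ of a given Hodge type $\bv$ are the points of a quotient $R^\bv$ of the framed deformation ring, constructed by Kisin \cite{Kis08}.

In the Taylor--Wiles--Kisin method automorphy spreads along the irreducible components of these rings, so one wants to know what the components are. In the Fontaine--Laffaille range there is at most one. For weights in $[0,1]$ Kisin \cite{Kis09} identified them with the connected components of a projective variety of lattices, and for $d=2$ these were determined in \cite{Kis09,Gee,Ima,Hel}. In higher dimension Chen--Nie \cite{CN} proved connectedness in some cases, and showed that it can fail even for irreducible $V_\F$. For larger weights the main results concern potential diagonalisability \cite{BLGGT}. Gao--Liu \cite{GL} proved this for $K$ unramified and weights in $[0,p-1]$. Under a cyclotomic-freeness hypothesis, Bartlett extended the range to $[0,p]$ in \cite{Bar1}, and then treated \emph{pseudo-Barsotti--Tate} Hodge types over any $K$ in \cite{Bar2}. These are the types for which, above each embedding of $k$, the weights lie in $[0,p]$ at one embedding of $K$ and in $[0,1]$ at the others. See also \cite{BLL} for $d=3$ and weights $\{0,1,2\}$. Such theorems allow $K$ to be enlarged, and they do not say what the components of $R^\bv$ are. In that direction Bartlett made a conjecture \cite[5.2.3]{Bar1}, which he proved for $d=2$. It predicts that, for $K$ unramified, weights in $[0,p]$ and $V_\F$ absolutely irreducible, each component contains the induction of a character.

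The purpose of this paper is to list the components. A semisimple $V_\F$ is a sum of inductions of characters $\overline\chi_\alpha$ from unramified extensions, once $\F$ is large enough. We call the Hodge--Tate weights $r$ of a collection of crystalline lifts $\chi_\alpha$ an \emph{expansion} if $V_r=\bigoplus\Ind\chi_\alpha$ has Hodge type $\bv$. An expansion is \emph{reduced} if it satisfies the explicit inequalities of Definition~\ref{reduced}.

\begin{theoremA}
Let $p$, $K$ and $d$ be arbitrary, let $V_\F$ be semisimple, and let $\bv$ be pseudo-Barsotti--Tate. (If $K$ is unramified this just means that the weights lie in $[0,p]$.) Then sending $r$ to the component containing $V_r$ is a bijection from the reduced expansions onto the irreducible components of $R^\bv$.
\end{theoremA}

Suppose for instance that $K$ is unramified and $V_\F=\Ind_{G_L}^{G_K}\overline\chi$ is absolutely irreducible. An expansion is a family of integers $r_\theta\in[0,p]$, indexed by the embeddings of the residue field of $L$. They are base $p$ digits for the exponent of $\overline\chi^{-1}$ on inertia, and there can be many choices because the digit $p$ is allowed. Put
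$$
y_\theta=r_\theta+r_{\theta\circ\varphi^{-1}}\,p^{-1}+r_{\theta\circ\varphi^{-2}}\,p^{-2}+\cdots .
$$
Then $r$ is reduced when $r_\theta>r_{\theta'}$ implies $y_\theta>y_{\theta'}$, for all $\theta,\theta'$ which agree on $k$.

Bartlett's conjecture follows from the proof. So do the potential diagonalisability theorems of \cite{Bar1,Bar2}, with no condition on the reduction. For unramified $K$ we also find that a non-zero $R^\bv$ is a domain as soon as a \emph{single} embedding is in the Fontaine--Laffaille range, and that for odd $p$ it has at most $\binom{d}{\lfloor d/2\rfloor}$ components, a bound which is attained. On the other hand $R^\bv$ can be reducible for an irreducible three-dimensional $V_\F$ and regular weights. We do not classify components for non-semisimple $V_\F$. The theorem is false for weights in $[0,p+1]$.

As in \cite{Bar1,Bar2} we use a projective $R^\bv$-scheme $\cL$ of Breuil--Kisin modules. Its closed fibre lies in a variety $X$ of strongly divisible lattices. This rests on a structure theorem going back to Gee--Liu--Savitt \cite{GLS14,GLS15}, of which Section~\ref{s2} gives a short proof valid for all $p$.

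The main work is in Section~\ref{s3}, where we compute $\pi_0(X)$. The \'etale $\varphi$-module of $V_\F$ is graded, and we stratify $X$ by taking leading terms. This stratification, the Lang map used to study it, and the idea of looking at its zero-dimensional strata come from Chen--Nie \cite{CN}, who treat Kisin varieties of irreducible representations without a crystalline condition. Bhatt--Gee--Kisin \cite{BGK} have used their idea to constrain reductions of crystalline representations. We show that the Lang map respects strong divisibility, that it can be made to work for all semisimple $V_\F$, and that it gives the compactly supported cohomology of each fibre of the leading term map. It follows that a stratum either is a new component or leaves $\pi_0$ unchanged.

In Section~\ref{s4} we prove that $\cL$ is regular, and that its closed fibre is open in $X$, wherever Frobenius is nilpotent. The comparison of dimensions there follows Bartlett, with nilpotence in place of cyclotomic-freeness. The last section deduces the theorem and its consequences.

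\section{Crystalline deformation rings}\label{s2}
\subsection{Integral $p$-adic Hodge theory}

\begin{sub}
Let $e$ be the ramification index of $K$. Fix a uniformiser $\pi$, with minimal polynomial $E(u)$ over $W(k)$, and compatible $p$-power roots of $\pi$, generating $K_\infty$. Let $C$ be the completion of $\overline K$ and $\Ainf=W(\cO_{C^\flat})$. We embed $\gS=W(k)[[u]]$ in $\Ainf$ by $u\mapsto[\pi^\flat]$, and put $\mu=[\epsilon]-1$ for a generator $\epsilon$ of $\Z_p(1)$. The ideal $\mu\Ainf$ does not depend on $\epsilon$.

Our conventions are those of \cite{Bar1}. The cyclotomic character has weight $-1$. The \'etale $\varphi$-module of a representation $V$ of $G_{K_\infty}$ is a submodule of $V\otimes_{\Z_p}W(C^\flat)$, and Breuil--Kisin modules $\gM$ are lattices in it. We write $\gM^\varphi$ for the image of $\varphi^*\gM\to\gM$. When $G_K$ acts on $V$ we consider the condition
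\begin{equation}\label{galois}
(\sigma-1)\gM\subset\gM\otimes_\gS u\varphi^{-1}(\mu)\Ainf\qquad\text{for all }\sigma\in G_K .
\end{equation}
\end{sub}

\begin{sub}
Let $F/\Q_p$ be a finite extension containing a Galois closure of $K$, with integers $\cO$, uniformiser $\varpi$ and residue field $\F$. For each $\tau\colon k\to\F$, number the embeddings $K\to F$ above $\tau$ as $\kappa_{\tau,1},\dots,\kappa_{\tau,e}$, and put $\pi_{\tau,j}=\kappa_{\tau,j}(\pi)$. If $B$ is an $\cO$-algebra, a module over $\gS_B=\gS\otimes_{\Z_p}B$ splits as $\gM=\bigoplus_\tau\gM_\tau$, and a Frobenius sends $\gM_{\tau\circ\varphi}$ to $\gM_\tau$.

A Hodge type $\bv$ consists of a multiset $\bv_{\tau,j}$ of $d$ integers for each $\kappa_{\tau,j}$. Throughout, $\bv$ is pseudo-Barsotti--Tate:
$$
\bv_{\tau,j}\subset[0,h_j],\qquad h_1=p,\quad h_2=\dots=h_e=1 .
$$
Put $h=\sum h_j=p+e-1$. A filtration of type $\bv_{\tau,j}$ is a decreasing filtration by direct summands with $\Fil^n$ of rank $\#\{a\in\bv_{\tau,j}: a\geq n\}$. Let $\delta$ be the sum over $\tau$ and $j$ of the dimensions of the varieties of such filtrations.

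The ring $R=R^\bv$ is reduced and $\cO$-flat, and $R[\frac1p]$ is regular and equidimensional of dimension $d^2+\delta$ \cite[3.3.8]{Kis08}. So each crystalline lift of type $\bv$ lies on exactly one irreducible component.
\end{sub}

\begin{proposition}[Kisin, Gee--Liu--Savitt]\label{hodge}
Let $V$ be a $G_K$-stable lattice in a crystalline representation with weights in $[0,p]$, and let $\gM$ be its Breuil--Kisin module. Then $\gM^\varphi\otimes_\gS\Ainf[\frac1\mu]=V\otimes_{\Z_p}\Ainf[\frac1\mu]$, and:
\begin{enumerate}
\item $\gM$ satisfies \eqref{galois}.
\item $(\gM/u\gM)[\frac1p]\cong D_{\operatorname{crys}}(V)$ as $\varphi$-modules.
\item Let $\widehat\gS=K[[u-\pi]]\subset B_{\operatorname{dR}}^+$. Inside $V\otimes B_{\operatorname{dR}}$ we have
$$
\gM^\varphi\otimes_\gS\widehat\gS=D_{\operatorname{dR}}(V)\otimes_K\widehat\gS,\qquad
\gM\otimes_\gS\widehat\gS=\sum_n\Fil^nD_{\operatorname{dR}}(V)\otimes_K(u-\pi)^{-n}\widehat\gS .
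$$
\end{enumerate}
\end{proposition}

See \cite[\S1.2 and 2.1.5]{Kis06}, \cite[4.10]{GLS14} and, for all $p$ and with our conventions, \cite[2.1.8--2.1.12]{Bar1}.

\begin{lemma}\label{integral}
In Proposition~\ref{hodge}, suppose $V$ is a representation over a finite flat $\cO$-algebra $\Lambda$ and $\gM$ has an $\gS_\Lambda$-basis $\mathbf m$. Let $\mathbf d$ be the $K\otimes_{\Z_p}\Lambda$-basis of $D_{\operatorname{dR}}(V)$ congruent to $\varphi(\mathbf m)$ modulo $u-\pi$, and write
$$
\varphi(\mathbf m)=\mathbf d\,Z,\qquad Z=1+\sum_{n\geq1}Z_n(u-\pi)^n .
$$
Then $Z_n$ has entries in $\pi\cO_K\otimes_{\Z_p}\Lambda$ for $1\leq n\leq p-1$.
\end{lemma}
\begin{proof}
As $\Lambda$ is free over $\Z_p$ we drop $\otimes_{\Z_p}\Lambda$ from the notation. Let $A=\Ainf\otimes_{W(k)}\cO_K\subset B_{\operatorname{dR}}^+$ and $\xi=u-\pi$. The kernel of Fontaine's map $\vartheta\colon A\to\cO_C$ is $\xi A$. Hence $\mu\in\xi A$ and $A\cap\xi^nB_{\operatorname{dR}}^+=\xi^nA$.

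Choose $\sigma\in G_K$ moving $\pi^{1/p}$. We may take $\epsilon$ such that $\sigma(u)=[\epsilon]u$. Then $\sigma(\xi)=\xi+u\mu=w\xi$ with $w\in1+uA$. Applying $\varphi$ to \eqref{galois} gives $\sigma(\varphi(\mathbf m))=\varphi(\mathbf m)(1+u^p\mu Q)$ for a matrix $Q$ over $\Ainf$. Since $\sigma$ fixes $\mathbf d$, this says $\sigma(Z)-Z=u^p\mu ZQ$. Divide by $u\mu=(w-1)\xi$:
$$
\sum_{n\geq1}Z_n(1+w+\dots+w^{n-1})\xi^{n-1}=u^{p-1}ZQ .
$$
Let $n\leq p-1$ and assume the result for $Z_1,\dots,Z_{n-1}$. Modulo $\xi^nB_{\operatorname{dR}}^+$ the entries of $Z$ lie in $A$, and $u^{p-1}=(\xi+\pi)^{p-1}$ lies in $\pi A$. So the $n$-th term on the left is congruent modulo $\xi^n$ to $\pi Q'$, for a matrix $Q'$ over $A$. The entries of $Q'$ then lie in $\xi^{n-1}A$. Dividing by $\xi^{n-1}$ and applying $\vartheta$, we find that $Z_n\,\vartheta(1+\dots+w^{n-1})$ has entries in $\pi\cO_C$. The second factor is congruent to $n$ modulo $\pi$, and so is a unit.
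\end{proof}

\subsection{Chains and strong divisibility}

\begin{definition}
Let $\gM$ be a Breuil--Kisin module over an $\cO$-algebra $B$. A \emph{chain} in $\gM$ is a sequence of $\gS_B$-submodules
$$
\gM^\varphi=L_0\subset L_1\subset\dots\subset L_e=\gM
$$
such that $L_{j,\tau}/L_{j-1,\tau}$ is killed by $(u-\pi_{\tau,j})^{h_j}$ and is $B$-projective of rank $\sum_{a\in\bv_{\tau,j}}a$.
\end{definition}

Chains are compatible with base change. So the map from $L_{j,\tau}/L_{j-1,\tau}$ to $(u-\pi_{\tau,j})^{-h_j}L_{j-1,\tau}/L_{j-1,\tau}$ is injective on every fibre, and its image is a direct summand.

\begin{sub}\label{L}
By \cite[2.2.11--2.2.15]{Bar1} there is a projective $R$-scheme $\cL^{\leq p}_{R,\operatorname{crys}}$ with generic fibre $\Spec R[\frac1p]$. Its points in an $R$-algebra $B$ which is finite over $\F$, or finite flat over $\cO$, are the projective Breuil--Kisin modules of $E$-height $\leq p$ for $V_B$ which satisfy \eqref{galois}. The modules $\gM/\gM^\varphi$ form a vector bundle on it, and chains are classified by a closed subscheme of a flag bundle.

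Over the reduced ring $R[\frac1p]$, Proposition~\ref{hodge}(3) shows that $\gM_\tau/\gM_\tau^\varphi$ is killed by $\prod_j(u-\pi_{\tau,j})^{h_j}$, and gives the ranks of the generalised eigenspaces of $u$. These eigenspaces define the unique chain there. As in \cite[\S3]{Bar2}, let $\cL$ be the closure of $\Spec R[\frac1p]$ in the scheme of chains. It is reduced, $\cO$-flat and projective over $R$, and it has the same irreducible components as $R$. Put $\cL_\F=\cL\otimes_R\F$. By properness every crystalline lift of type $\bv$ specialises to a point of $\cL_\F$.
\end{sub}

\begin{definition}\label{path}
Let $B$ be an $\F$-algebra and $\gN$ a projective $\gS_B$-module of rank $d$. Put $L_0=\varphi^*\gN$ and let $D$ be the image of $\gN\otimes1$ in $L_0/u^pL_0$, so that
$$
u^{-p}L_0/L_0=\bigoplus_{n=1}^pu^{-n}D .
$$
A \emph{path from $\gN$} is a sequence of submodules $L_0\subset L_1\subset\dots\subset L_e$ of $L_0[\frac1u]$ such that, for each $\tau$:
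\begin{enumerate}
\item $L_{1,\tau}/L_{0,\tau}=\bigoplus_{n=1}^pu^{-n}\Fil^n$ for a filtration of type $\bv_{\tau,1}$ on $D_\tau$.
\item For $j\geq2$, $L_{j,\tau}/L_{j-1,\tau}=u^{-1}\Fil^1$ for a filtration of type $\bv_{\tau,j}$ on $L_{j-1,\tau}/uL_{j-1,\tau}$.
\end{enumerate}
A chain in $\gM$ is \emph{strongly divisible} if it is a path from $\gM$, where $\varphi^*\gM[\frac1u]$ and $\gM[\frac1u]$ are identified by Frobenius.
\end{definition}

\begin{sub}
The paths from $\gN$ are classified by a tower of flag bundles $P(\gN)$, smooth and projective of relative dimension $\delta$ over $B$.

Let $M$ be the \'etale $\varphi$-module of $V_\F$. Let $X$ be the $\F$-scheme classifying Breuil--Kisin modules in $M$ with a strongly divisible chain. No Galois condition is imposed here. Strong divisibility asks that the subbundle $L_1/L_0$ be compatible with a direct sum decomposition, with summands of given ranks. This is a closed condition, so $X$ is projective by \cite[1.3]{Kis08}.
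\end{sub}

\begin{proposition}\label{SD}
If $B$ is a finite local $\F$-algebra, the chain attached to any $B$-point of $\cL$ is strongly divisible. In particular $\cL_\F$ is a closed subscheme of $X$.
\end{proposition}
\begin{proof}
Since $\cL$ is reduced and flat, the point factors through a $\Lambda$-point with $\Lambda$ local and finite flat over $\cO$ \cite[4.1.2]{Bar1}. Let $(\gM,L_\bullet)$ be the corresponding object over $\Lambda$. Then $\gM$ is free over $\gS_\Lambda$ and is the Breuil--Kisin module of $V_\Lambda$. Fix $\tau$ and put $\xi=u-\pi_{\tau,1}$.

By Lemma~\ref{integral}, the $\kappa_{\tau,1}$-part of $\mathbf d$ is a $\Lambda[u]/\xi^p$-basis of $L_{0,\tau}/\xi^pL_{0,\tau}$, congruent modulo $\varpi$ to the basis given by $\varphi(\mathbf m)$. Let $D_\Lambda$ be its $\Lambda$-span. Then $\xi^{-p}L_{0,\tau}/L_{0,\tau}=\bigoplus_{n=1}^p\xi^{-n}D_\Lambda$, and this lifts the decomposition in Definition~\ref{path}.

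After inverting $p$, the submodule $L_{1,\tau}/L_{0,\tau}$ is the $\xi$-primary part of $\gM_\tau/\gM_\tau^\varphi$. By Proposition~\ref{hodge}(3) this is $\bigoplus\xi^{-n}\Fil^n$, where $\Fil$ is the Hodge filtration on $D_\Lambda[\frac1p]$. Being a direct summand, $L_{1,\tau}/L_{0,\tau}$ therefore equals $\bigoplus\xi^{-n}(D_\Lambda\cap\Fil^n)$. Each $D_\Lambda\cap\Fil^n$ is then a direct summand of the required rank. Now base change to $B$.
\end{proof}

\section{Strongly divisible lattices in the semisimple case}\label{s3}

From now on $V_\F$ is semisimple.

\subsection{Expansions}

\begin{sub}
We take $F$ large enough that
$$
V_\F=\bigoplus_{\alpha}\Ind_{G_{K_\alpha}}^{G_K}\overline\chi_\alpha,\qquad \alpha=1,2,\dots,
$$
where the summands are absolutely irreducible, $K_\alpha/K$ is unramified with residue field $k_\alpha$, and $F$ contains a Galois closure of each $K_\alpha$. We arrange that isomorphic summands are adjacent and are given by the same character. Let $a(\alpha)$ number the isomorphism classes in the order in which they occur.

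Let $I$ be the set of pairs $i=(\alpha,\theta)$ with $\theta\colon k_\alpha\to\F$, and let $I_\tau$ consist of the $d$ pairs with $\theta|_k=\tau$. Put $s(\alpha,\theta)=(\alpha,\theta\circ\varphi)$. The embeddings of $K_\alpha$ in $F$ are indexed by the pairs $(\theta,j)$. Write $\omega_\theta$ for the fundamental character of inertia attached to $\theta$, so that $\omega_{\theta\circ\varphi}=\omega_\theta^p$.
\end{sub}

\begin{definition}\label{reduced}
An \emph{expansion} is a family of integers $r=(r_{i,j})$, for $i\in I$ and $1\leq j\leq e$, such that $\{r_{i,j}\}_{i\in I_\tau}=\bv_{\tau,j}$ for all $\tau,j$ and
\begin{equation}\label{inertia}
\overline\chi_\alpha=\prod_\theta\omega_\theta^{-|r_{(\alpha,\theta)}|}\quad\text{on inertia},\qquad\text{where }|r_i|=\sum_jr_{i,j}.
\end{equation}
Define rational numbers $y_{i,j}\geq0$, for $0\leq j\leq e$, by
$$
y_{i,e}=\sum_{n\geq1}|r_{s^{-n}(i)}|\,p^{-n},\qquad y_{i,j-1}=y_{i,j}+r_{i,j}.
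$$
Thus $y_{i,0}=p\,y_{s(i),e}$. The expansion is \emph{reduced} if:
\begin{itemize}
\item[(R1)] Whenever $i=(\alpha,\theta)$ and $i'=(\alpha',\theta')$ lie in the same $I_\tau$, and $(y_{i,j-1},\alpha)<(y_{i',j-1},\alpha')$ lexicographically, we have $r_{i,j}\leq r_{i',j}$.
\item[(R2)] Whenever $a(\alpha)=a(\alpha+1)$, we have $y_{(\alpha,\theta),j}\geq y_{(\alpha+1,\theta),j}$ for all $\theta$ and $j$.
\end{itemize}
\end{definition}

So (R1) says that at each step the largest digits are subtracted from the largest numbers. Condition (R2) accounts for permutations of equal summands.

By \eqref{inertia}, $\overline\chi_\alpha$ has an $\cO$-valued crystalline lift $\chi_\alpha$ with weights $r_{(\alpha,\theta),j}$, namely a product of Lubin--Tate characters and an unramified character. We choose such lifts and put $V_r=\bigoplus\Ind\chi_\alpha$.

\begin{sub}\label{monomial}
Induction from $K_\alpha$ corresponds to restriction of scalars on $\varphi$-modules. By the classification in rank one, $M$ therefore has an $\F((u))$-basis $(m_i)_{i\in I}$ with $m_i\in M_\tau$ for $i\in I_\tau$ and
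$$
\varphi(m_{s(i)})=c_iu^{b_i}m_i,\qquad c_i\in\F^\times,\quad b_i\in\Z,
$$
and $\overline\chi_\alpha=\prod_\theta\omega_\theta^{-b_{(\alpha,\theta)}}$ on inertia. We make the same choices for equal summands. Define $\deg m_i\in\Q$ by $p\deg m_{s(i)}=b_i+\deg m_i$, and give the \emph{monomial} $u^nm_i$ degree $n+\deg m_i$. Then $\varphi$ multiplies degrees by $p$.

For any $\theta$, the restriction of $\overline\chi_\alpha$ to inertia is $\omega_\theta$ raised to the power $-(\#k_\alpha-1)\deg m_{(\alpha,\theta)}$. This has two consequences.
\begin{enumerate}
\item Condition \eqref{inertia} is equivalent to $y_{i,e}\equiv\deg m_i$ modulo $\Z$ for all $i$.
\item Distinct elements $(\alpha,\theta)$ and $(\alpha,\theta')$ of $I_\tau$ give degrees which are distinct modulo $\Z$. Indeed the conjugates of $\overline\chi_\alpha$ are distinct by irreducibility. As characters of $K_\alpha^\times$ they agree on $\pi$, so they are distinct on inertia.
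\end{enumerate}
Given an expansion $r$, let $L_j\subset M$ be spanned by the monomials of degree $y_{i,j}$ in the lines $\F((u))m_i$. These exist by (1), and they define a point $x_r\in X(\F)$. Again by (1), every point of $X$ whose lattices are spanned by monomials is $x_r$ for a unique $r$.

The Breuil--Kisin module of $V_r$ and its chain split into rank one pieces indexed by $I$, with steps of rank $r_{i,j}$ by Proposition~\ref{hodge}(3). So $V_r$ specialises to $x_r$.
\end{sub}

\begin{theorem}\label{pi0}
Each connected component of $X_{\overline\F}$ contains $x_r$ for exactly one reduced expansion $r$.
\end{theorem}

As the $x_r$ are rational points, the same then holds for $X$. For the rest of this section we extend scalars from $\F$ to $\overline\F$ and give all varieties their reduced structure. Cohomology has coefficients in $\Q_\ell$, for some $\ell\neq p$.

\subsection{Leading terms}

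\begin{sub}
Order $\Q\times\Z$ lexicographically, and give $u^nm_{(\alpha,\theta)}$ the \emph{bidegree} $(n+\deg m_{(\alpha,\theta)},\,a(\alpha))$. Let $M_\tau^\gamma$ be the span of the monomials of bidegree $\gamma$ in $M_\tau$, and define $M_\tau^{\geq\gamma}$ and $M_\tau^{>\gamma}$ as the corresponding closed spans. The \emph{leading term} of a non-zero element of $M_\tau$ is its non-zero homogeneous part of least bidegree. For a lattice $L=\bigoplus L_\tau$, let $\gr L$ be the lattice generated by the leading terms of the elements of the $L_\tau$. We call $L$ \emph{graded} if $L=\gr L$. A path is graded if all of its lattices are.

Let $\mathfrak n$ be the set of $\overline\F((u))$-linear endomorphisms of $M$ which send $M_\tau^{\geq\gamma}$ into $M_\tau^{>\gamma}$ for all $\tau$ and $\gamma$. Its elements are topologically nilpotent, so $1+\mathfrak n$ is a group. Two lattices have the same $\gr$ exactly when they lie in one orbit of this group. Indeed $1+\mathfrak n$ preserves leading terms. Conversely, a homogeneous basis of $\gr L$ is the list of leading terms of a basis of $L$, and the map from the first basis to the second lies in $1+\mathfrak n$.

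For an endomorphism $t$, define $\varphi(t)$ by $\varphi(t)\circ\varphi=\varphi\circ t$. If $t$ sends a monomial to a monomial and raises the degree by $q$, then $\varphi(t)$ goes between the same two summands of $V_\F$ and raises the degree by $pq$. Hence $\varphi(\mathfrak n)\subset\mathfrak n$.

For a lattice $\gN\subset M$ we regard paths from $\gN$ as sequences of lattices in $M$. By transport of structure, for $g\in1+\mathfrak n$,
\begin{equation}\label{transport}
\varphi(g)\,P(\gN)=P(g\gN).
\end{equation}
A point of $X$ is a path from some $\gN$ which ends at $L_e=\gN$.
\end{sub}

\begin{sub}\label{U}
Choose $c>0$ such that all lattices occurring in points of $X$ contain every monomial of degree $\geq c$ and involve none of degree $<-c$. The same then holds on their orbits. Let $\overline{\mathfrak n}$ be the quotient of $\mathfrak n$ by the $\varphi$-stable ideal of maps raising degrees by at least $2c$. This is a finite-dimensional nilpotent algebra, and $1+\mathfrak n$ acts on these orbits through the unipotent algebraic group $U=1+\overline{\mathfrak n}$. The stabiliser of $L$ is $\{1+t: tL\subset L\}$, which is an affine space.

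We shall use the following observation. Let $O$ be one of these orbits, and let $q\colon Y\to O$ be a $U$-equivariant morphism whose fibres are affine spaces of dimension $n$. Then $Rq_!\Q_\ell$ is an equivariant sheaf of rank one placed in degree $2n$. It is constant because stabilisers are connected. By base change, for any $S\to O$,
\begin{equation}\label{shift}
H^i_c(Y\times_OS)\cong H_c^{i-2n}(S).
\end{equation}
\end{sub}

\begin{lemma}\label{lang}
The map $g\mapsto\varphi(g)^{-1}g$ is an automorphism of the variety $U$.
\end{lemma}
\begin{proof}
First, $1-\varphi$ is invertible on $\overline{\mathfrak n}$. On the part of positive degree $\varphi$ is nilpotent. A $\varphi$-fixed element of degree zero is a $G_{K_\infty}$-endomorphism of $V_\F\otimes\overline\F$ sending each isotypic part into the sum of the later ones. It vanishes because $V_\F$ is tame and $G_{K_\infty}$ surjects onto the tame quotient of $G_K$.

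Now write $g=1+t$. The equation $\varphi(g)^{-1}g=g'$ becomes
$$
t-\varphi(t)g'=g'-1 .
$$
The left side is linear in $t$. It preserves the powers of $\overline{\mathfrak n}$ and induces $1-\varphi$ on their successive quotients. So its determinant is a non-zero constant independent of $g'$. By Cramer's rule there is a unique solution $t$, and it is a polynomial in $g'$.
\end{proof}

\begin{sub}
Let $x=(L^x_j)$ be a graded path from a graded lattice. For each $\tau$ and $j$, choose a homogeneous basis of $L^x_{j-1,\tau}$, and integers $r(b)$ for its members $b$, such that the $u^{-r(b)}b$ form a basis of $L^x_{j,\tau}$. Count the pairs $(b,b')$ for which $b$ has smaller bidegree than $b'$ and $r(b)>r(b')$. Let $\iota(x)$ be the sum of these counts over $\tau$ and $j$.

This number depends only on the dimensions of the homogeneous parts of the filtrations in Definition~\ref{path}. So it is locally constant in families of graded points of $X$.
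\end{sub}

\begin{lemma}\label{cells}
Let $\gN$ be graded. Then $\gr$ sends paths from $\gN$ to paths from $\gN$. If $x\in P(\gN)$ is a graded point of $X$, the variety $P_x=\{L\in P(\gN):\gr L=x\}$ has the compactly supported cohomology of $\mathbb A^{\iota(x)}$.
\end{lemma}
\begin{proof}
Consider a finite-dimensional vector space graded by a totally ordered set. The filtrations whose leading terms form a given graded filtration make up one orbit under the unipotent radical of the parabolic subgroup defined by the grading. This orbit is an affine space, and its dimension is the number of pairs $(b,b')$ as above.

For $j=1$ the space $D$ is graded, and $u^{-p}L_0/L_0=\bigoplus u^{-n}D$ is a decomposition of graded spaces. So if $L_1$ corresponds to $\Fil$, then $\gr L_1$ corresponds to $\gr\Fil$. Thus $\gr L_1$ satisfies (1) of Definition~\ref{path}, and the $L_1$ with $\gr L_1=L_1^x$ form an affine space of the required dimension.

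For $j\geq2$, translate by an element of $1+\mathfrak n$ so that $L_{j-1}$ is graded. The same argument applies to $L_{j-1}/uL_{j-1}$, and the first assertion follows. Let $O_j$ be the orbit of $L_j^x$. We also see that
$$
\{(L,L')\in O_{j-1}\times O_j: L\subset L'\subset u^{-1}L\}\longrightarrow O_{j-1}
$$
is an equivariant map whose fibres are affine spaces of the required dimension. The variety $P_x$ is obtained from the affine space of the $L_1$ by successive base changes of these maps. We conclude by \eqref{shift}.
\end{proof}

\begin{proposition}\label{fibres}
The operation $\gr$ sends points of $X$ to points of $X$. If $x\in X$ is graded, then $X_x=\{L\in X:\gr L=x\}$ has the compactly supported cohomology of $\mathbb A^{\iota(x)}$.
\end{proposition}
\begin{proof}
Let $L\in X$, put $\gN=\gr L_e$, and write $L_e=g\gN$. By \eqref{transport}, $\varphi(g)^{-1}L$ is a path from $\gN$, and it has the same leading terms as $L$. By Lemma~\ref{cells}, $\gr L$ is a path from $\gN$. It ends at $\gN$, so it lies in $X$.

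Now let $x$ be graded, ending at $\gN$, and put
$$
\widetilde X=\{(g,L)\in U\times X_x: g\gN=L_e\},\qquad
\widetilde P=\{(g',L')\in U\times P_x: g'\gN=L'_e\}.
$$
Both are base changes of the orbit map $U\to U\gN$. So by \eqref{shift} their compactly supported cohomology is that of $X_x$ and of $P_x$, shifted by the same amount. The morphism
$$
\widetilde X\to\widetilde P,\qquad(g,L)\mapsto(\varphi(g)^{-1}g,\ \varphi(g)^{-1}L)
$$
is an isomorphism. Indeed Lemma~\ref{lang} recovers $g$ from $g'$, and then $L=\varphi(g)L'$ is a path from $g\gN$ which ends at $\varphi(g)g'\gN=g\gN$. The result follows from Lemma~\ref{cells}.
\end{proof}

\subsection{Connected components}

\begin{sub}\label{strata}
Partition $X$ into finitely many \emph{strata} according to the dimensions of all the spaces $\gr L_j\cap M_\tau^\gamma$. It is equivalent to fix the dimensions of all the $L_j\cap M_\tau^{\geq\gamma}$, taken modulo the part of degree $\geq c$. These last dimensions are upper semicontinuous. Hence, if we list the strata so that their sum is non-increasing, the union of any initial segment is closed.

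On a stratum $S$ these intersections form vector bundles, so $\gr$ is a morphism from $S$ to its subvariety $S^{\gr}$ of graded points. The variety $S^{\gr}$ is closed in a product of Grassmannians of the $M_\tau^\gamma$, and so is projective.
\end{sub}

\begin{lemma}\label{base}
Each non-empty stratum $S$ contains $x_r$ for exactly one expansion $r$ satisfying \textup{(R2)}. The variety $S^{\gr}$ is connected, $\iota$ is constant on it, and this constant is zero if and only if $r$ is reduced.
\end{lemma}
\begin{proof}
Let $n_a$ be the multiplicity of the $a$-th isomorphism class in $V_\F$. The group $\prod_a\operatorname{GL}_{n_a}$ acts on $M$, commuting with $\varphi$ and preserving bidegrees. So it acts on $S^{\gr}$. By \ref{monomial}(2), a non-zero $M_\tau^\gamma$ has basis $u^nm_{(\alpha,\theta)}$, with $n$ and $\theta$ fixed and $\alpha$ running through one isomorphism class. Thus it is the standard representation of one factor.

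Take the Borel subgroup whose stable subspaces in these representations are spanned by final segments of the bases. Its graded fixed points in $X$ are exactly the $x_r$ satisfying (R2). A stable subspace is determined by its dimension, so $S^{\gr}$ has at most one fixed point. By Borel's theorem each connected component of $S^{\gr}$ has one. This proves everything but the last claim.

By definition, $\iota(x_r)=0$ says that (R1) holds with $a(\alpha)$ and $a(\alpha')$ in place of $\alpha$ and $\alpha'$. The remaining cases of (R1) have $y_{i,j-1}=y_{i',j-1}$, $a(\alpha)=a(\alpha')$ and $\alpha<\alpha'$. Then $\theta=\theta'$ by \ref{monomial}(2). So (R2) gives $y_{i,j}\geq y_{i',j}$, which means $r_{i,j}\leq r_{i',j}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{pi0}]
Add the strata one at a time, in the order of \ref{strata}. Let $Y'\subset Y$ be consecutive closed unions, with $Y\smallsetminus Y'=S$, and let $r$ be attached to $S$ by Lemma~\ref{base}.

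Suppose $r$ is not reduced. Then $\iota>0$ on $S^{\gr}$, so $R^i\gr_!\Q_\ell=0$ for $i\leq1$ by Proposition~\ref{fibres}. Hence $H^0_c(S)=H^1_c(S)=0$. The exact sequence
$$
H^0_c(S)\to H^0(Y)\to H^0(Y')\to H^1_c(S)
$$
shows that $\pi_0(Y')\to\pi_0(Y)$ is a bijection.

Suppose $r$ is reduced. Then each fibre of $S\to S^{\gr}$ has the compactly supported cohomology of a point, and so is a point. Thus $S=S^{\gr}$ is projective and connected. It is therefore closed as well as open in $Y$, and it is one new connected component, containing $x_r$.
\end{proof}

\section{Local structure of $\cL$ at nilpotent points}\label{s4}
\subsection{Extending Galois actions}

\begin{lemma}\label{actions}
Let $W$ be a finite-dimensional representation of $G_{K_\infty}$ over $\F_p$. Let $\gM$ be a $k[[u]]$-lattice in its \'etale $\varphi$-module with $u^h\gM\subset\gM^\varphi\subset\gM$, and suppose $\varphi$ is nilpotent on $\gM/u\gM$.
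\begin{enumerate}
\item At most one extension of the action on $W$ to $G_K$ satisfies \eqref{galois}.
\item If $W$ is semisimple over $G_{K_\infty}$, such an extension is tamely ramified.
\end{enumerate}
\end{lemma}
\begin{proof}
Normalise the valuation on $C^\flat$ by $v(u)=1$. Then $v(\epsilon-1)=ep/(p-1)$, and the image $z$ of $u\varphi^{-1}(\mu)$ has valuation $h/(p-1)$. Choose a basis $\mathbf m$ of $\gM$ and write $\varphi(\mathbf m)=\mathbf m\Phi$. Then $u^h\Phi^{-1}$ is integral. Nilpotence means that $\Phi\varphi(\Phi)\cdots\varphi^n(\Phi)\to0$.

For an extension satisfying \eqref{galois}, and $\sigma\in G_K$, write $\sigma(\mathbf m)=\mathbf mT$. Then $T\equiv1$ modulo $z$ and $T=\Phi\varphi(T)\sigma(\Phi)^{-1}$. If $T'$ comes from a second such extension, the integral matrix $\Delta=(T-T')/z$ satisfies
$$
\Delta=\Phi\,\varphi(\Delta)\cdot z^{p-1}\sigma(\Phi)^{-1}.
$$
The last factor is integral, so iterating gives $\Delta=0$. This proves (1).

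In (2), wild inertia in $G_{K_\infty}=G_{k((u))}$ acts trivially on $W$, being a normal pro-$p$ subgroup. So any $w\in W$ can be written as $\mathbf m\,\mathbf a$, where $\mathbf a$ has entries in $l((u^{1/n}))$ with $l/k$ finite and $p\nmid n$. From $\varphi(w)=w$ we get $\varphi(\mathbf a)=\Phi^{-1}\mathbf a$, and hence $v(\mathbf a)\geq-h/(p-1)$.

Let $\sigma$ lie in the wild inertia subgroup of $G_K$. It fixes $l$ and multiplies $u^{1/n}$ by an $n$-th root $\eta$ of $\sigma(u)/u$. We have $v(\eta-1)>0$ because wild inertia is pro-$p$. Therefore
$$
v(\eta-1)=v(\sigma(u)/u-1)\geq ep/(p-1)\geq h/(p-1),
$$
and $\sigma(\mathbf a)-\mathbf a$ is integral. It follows that
$$
\sigma(w)-w=\mathbf m\bigl((T-1)\sigma(\mathbf a)+\sigma(\mathbf a)-\mathbf a\bigr)\in\gM\otimes_{k[[u]]}\cO_{C^\flat}.
$$
This element is fixed by $\varphi$, which is topologically nilpotent on $\gM\otimes\cO_{C^\flat}$. So it is zero.
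\end{proof}

\subsection{Counting deformations}

\begin{sub}
Let $x=(\gM,L_\bullet)\in X(\F)$, and let $B$ be a finite local $\F$-algebra with residue field $\F$ and maximal ideal $\mathfrak m_B$. Let $\mathcal D_x(B)$ be the set of pairs consisting of a framed deformation of $V_\F|_{G_{K_\infty}}$ to $B$, and a Breuil--Kisin module for it with a strongly divisible chain, lifting $x$.
\end{sub}

\begin{lemma}\label{count}
The set $\mathcal D_x(B)$ has $(\#\mathfrak m_B)^{d^2+\delta}$ elements.
\end{lemma}
\begin{proof}
Put $\gM_B=\gM\otimes_\F B$, and let $\mathcal G$ be the group of its $\gS_B$-linear automorphisms which are trivial modulo $\mathfrak m_B$. Let $\Sigma$ be the set of pairs, lifting $x$, of a Frobenius $\Phi\colon\varphi^*\gM_B\to\gM_B$ and a strongly divisible chain. Such a pair is the same as a path $L$ from $\gM_B$ together with an isomorphism $L_e\cong\gM_B$, both lifting the given ones. So $\mathcal G$ acts freely on $\Sigma$ by $\Phi\mapsto g\Phi$. There are $(\#\mathfrak m_B)^\delta$ orbits, because $P(\gM)$ is smooth of dimension $\delta$.

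There is a second action, $\Phi\mapsto g\Phi\varphi(g)^{-1}$, whose orbits are the isomorphism classes of deformations of $x$. We compare the two as in \cite[\S2]{PR}. Take $N>h$ and let $\mathcal G_N\subset\mathcal G$ be the normal subgroup of finite index given by $g\equiv1$ modulo $u^N$. It fixes all chains in $\gM_B$. For $g'\in\mathcal G_N$ the map $g\mapsto g'\Phi\varphi(g)\Phi^{-1}$ is a contraction of $\mathcal G_N$, since $u^h\Phi^{-1}$ is integral and $pN-h>N$. So $g\Phi\varphi(g)^{-1}=g'\Phi$ has a unique solution $g\in\mathcal G_N$. Conversely every $g\in\mathcal G_N$ arises from some $g'\in\mathcal G_N$. Hence both actions of $\mathcal G_N$ are free and they have the same orbits.

Counting these orbits in two ways gives
$$
\sum\frac1{\#\operatorname{Aut}}=(\#\mathfrak m_B)^\delta,
$$
where the sum runs over isomorphism classes of deformations of $x$. Each deformation gives a representation of $G_{K_\infty}$ on a free $B$-module \cite[1.2.7]{Kis09}. This module has $(\#\mathfrak m_B)^{d^2}$ bases lifting the given basis of $V_\F$, and the automorphisms of the deformation permute them freely. The lemma follows.
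\end{proof}

\begin{sub}
Call a closed point of $X$ \emph{nilpotent} if $\varphi$ is nilpotent on $\gM/u\gM$. The coefficients of the characteristic polynomial of this endomorphism are regular functions on the projective scheme $X$. So on each connected component either all closed points are nilpotent or none is.
\end{sub}

\begin{proposition}\label{local}
Let $x$ be a nilpotent closed point of $\cL_\F$. Then $\cO_{\cL,x}$ is regular, and $\cL_\F$ contains an open neighbourhood of $x$ in $X$.
\end{proposition}
\begin{proof}
After an unramified extension of $F$ we may assume that $x$ is an $\F$-point. Let $A$ be the completion of $\cO_{\cL,x}/\varpi$. It has dimension at least $d^2+\delta$, since $\cL$ is flat with generic fibre $\Spec R[\frac1p]$ (cf. \cite[4.1.1]{Bar1}). Proposition~\ref{SD} gives maps $\operatorname{Hom}(A,B)\to\mathcal D_x(B)$. They are injective by Lemma~\ref{actions}(1), applied to the underlying $\F_p$-representations.

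Taking $B$ to be the dual numbers, Lemma~\ref{count} shows that $A$ has embedding dimension at most $d^2+\delta$. So $A$ is a power series ring in $d^2+\delta$ variables, and $\cO_{\cL,x}$ is regular. Now $\operatorname{Hom}(A,B)$ and $\mathcal D_x(B)$ have the same cardinality for every $B$, so the injections are bijections.

A $B$-point of $X$ through $x$ is an element of $\mathcal D_x(B)$ whose $G_{K_\infty}$-representation is the constant deformation $V_\F\otimes B$. It therefore comes from a $B$-point of $\cL$. The resulting action of $G_K$ is tame by Lemma~\ref{actions}(2). A tame action is determined by its restriction to $G_{K_\infty}$, so this one is constant too. Thus the point lies in $\cL_\F$. We conclude that $\cL_\F$ and $X$ have the same completed local ring at $x$.
\end{proof}

\begin{corollary}\label{connect}
If two crystalline lifts of type $\bv$ specialise to the same connected component $X'$ of $X$, and the points of $X'$ are nilpotent, then the lifts lie on the same irreducible component of $R^\bv$.
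\end{corollary}
\begin{proof}
By Proposition~\ref{local}, $X'\cap\cL_\F$ is open and closed in $X'$. It is non-empty, so $X'\subset\cL_\F$. By regularity, the irreducible components of $\cL$ meet $X'$ in disjoint closed subsets. Hence only one of them meets $X'$, and it contains both lifts.
\end{proof}

\section{Applications to deformation rings}
\subsection{Irreducible components}

\begin{sub}\label{sim}
Following \cite[\S1.4]{BLGGT}, write $V\sim V'$ for two crystalline lattices if, after enlarging $F$, they have isomorphic reductions and lie on a common irreducible component of a crystalline deformation ring. We use the following facts from \emph{loc. cit.} This is an equivalence relation. It does not depend on the framings or on the identification of the reductions. It is compatible with direct sums. Finally, if $V$ has semisimple reduction and $V^0\subset V$ is saturated and $G_K$-stable, then $V\sim V^0\oplus V/V^0$.
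\end{sub}

We can now prove the theorem of the introduction.

\begin{theorem}\label{main}
Let $V_\F$ be semisimple and $\bv$ pseudo-Barsotti--Tate. Every irreducible component of $R^\bv$ contains $V_r$ for exactly one reduced expansion $r$.
\end{theorem}
\begin{proof}
An irreducible component of $\cL$ is proper over the complete local ring $R$, so its closed fibre is connected. By Proposition~\ref{SD} this fibre lies in one connected component of $X$. Since $V_r$ specialises to $x_r$, uniqueness follows from Theorem~\ref{pi0}.

For existence we must show that any crystalline lift $V$ of type $\bv$ satisfies $V\sim V_r$ for some reduced $r$. We may enlarge $F$. Suppose first that $V$ has no non-zero inertia invariants. The weights are non-negative, so the slope zero part of $D_{\operatorname{crys}}(V)$ is weakly admissible and corresponds to an unramified subrepresentation. It is therefore zero. By Proposition~\ref{hodge}(2), $V$ specialises to a nilpotent point. Theorem~\ref{pi0} and Corollary~\ref{connect} give the required $r$.

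In general let $V^0$ be the inertia invariants of $V$, and put $V^+=V/V^0$. A crystalline representation with all weights zero is unramified, so $V^+$ has no non-zero inertia invariants. Its Hodge type is pseudo-Barsotti--Tate. Identify its reduction with a sum of some of the summands of $V_\F$, taking the earliest indices in each isomorphism class. By the first case, $V^+\sim V_{r^+}$ with $r^+$ reduced. Triangularising Frobenius on $V^0$ and using \ref{sim}, we get $V\sim V_r$, where $r$ extends $r^+$ by zero.

It remains to check that $r$ is reduced. The new indices have $y_{i,j}=0$ and come last in their isomorphism classes, so (R2) holds. In (R1) there is nothing to prove if $i$ is new. If $i'$ is new then $y_{i,j-1}=0$, which forces $r_{i,j}=0$.
\end{proof}

\begin{corollary}
A semisimple $V_\F$ has a crystalline lift of pseudo-Barsotti--Tate type $\bv$ if and only if it has an expansion of that type. Every crystalline representation of pseudo-Barsotti--Tate type is potentially diagonalisable.
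\end{corollary}
\begin{proof}
The first statement is immediate. For the second, the choice of lattice does not matter \cite[1.4.1]{BLGGT}, and after enlarging $F$ there is one with semisimple reduction. It lies on the component of some $V_r$, and $V_r$ is a sum of characters over an unramified extension.
\end{proof}

\subsection{The unramified case}

In this subsection $e=1$, and we drop the index $j$ from $r_{i,j}$ and $\bv_{\tau,j}$. The next statement is \cite[Conjecture 5.2.3]{Bar1}.

\begin{corollary}
Let $V_\F=\Ind_{G_L}^{G_K}\overline\chi$ be absolutely irreducible. Let $Y$ be the scheme of Breuil--Kisin modules for $V_\F$ of $E$-height $\leq p$ which satisfy \eqref{galois}. Then every connected component of $Y$ contains the restriction of scalars of a rank one Breuil--Kisin module for $\overline\chi$.
\end{corollary}
\begin{proof}
By \cite[3.2.2]{Bar1}, the closed points of $Y$ are the lattices $\gM$ of height $\leq p$ with a $k[[u]]$-basis $(f_n)$ such that suitable $u^{t_n}f_n$ form a $k[[u^p]]$-basis of $\varphi(\gM)$. This says exactly that $\gM^\varphi\subset\gM$ is a path for some $\bv$. So, as a topological space, $Y$ is the union over $\bv$ of the closed subsets $X$. Apply Theorem~\ref{pi0}, and note that each $x_r$ is such a restriction of scalars.
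\end{proof}

\begin{corollary}\label{bound}
Let $V_\F$ be semisimple and let $\bv$ have weights in $[0,p]$.
\begin{enumerate}
\item If $\max\bv_\tau-\min\bv_\tau\leq p-2$ for at least one $\tau$, then $R^\bv$ is zero or a domain.
\item If $p$ is odd, then $R^\bv$ has at most $\binom d{\lfloor d/2\rfloor}$ irreducible components. This bound is attained for every $K$ and $d$.
\end{enumerate}
\end{corollary}
\begin{proof}
A reduced expansion is determined by the numbers $(y_{i,1})_{i\in I_\tau}$ for any one $\tau$. Indeed the numbers at $\tau\circ\varphi$ give $y_{i,0}=py_{s(i),1}$ for $i\in I_\tau$. The pairs $(y_{i,0},\alpha)$ are distinct by \ref{monomial}(2), so (R1) determines the $r_i$, and hence the $y_{i,1}$, for $i\in I_\tau$.

For (1), let $n_i\in\Z$ be the difference between the values of $y_{i,1}$ for two expansions $r$ and $r'$. Their digits differ by at most $p$, and by less above $\tau$. So $|n_i|<p/(p-1)$, that is, $|n_i|\leq1$. For $i\in I_\tau$ we get $|pn_{s(i)}|=|n_i+r_i-r_i'|\leq p-1$. Thus $n_{s(i)}=0$, and there is at most one reduced expansion.

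For (2), $y_{i,1}$ lies in $[0,p/(p-1)]$ and in a fixed class modulo $\Z$, so it takes at most two values. The sum $\sum_{i\in I_\tau}y_{i,1}$ depends only on $\bv$. Hence the number of $i\in I_\tau$ taking the larger value is fixed, which gives the bound. To attain it, let $V_\F$ be a sum of $d$ distinct unramified characters, and let each $\bv_\tau$ consist of $\lfloor d/2\rfloor$ copies of $p-1$ and otherwise of zeros. Giving all digits $p-1$ to any $\lfloor d/2\rfloor$ of the characters defines a reduced expansion.
\end{proof}

\subsection{Final remarks}

In the last example the components are told apart by their unramified subrepresentations. The next one has no such explanation.

\begin{example}
Let $p\geq3$, let $K$ be unramified of degree $4$, and let $L/K$ be unramified of degree $3$. Fix an embedding $\theta$ of the residue field of $L$. List $\theta,\theta\circ\varphi^{-1},\dots,\theta\circ\varphi^{-11}$ row by row in a $3\times4$ array, so that the columns are the sets $I_\tau$. Consider
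$$
r=\begin{pmatrix}p&p-2&p&0\\1&0&0&1\\0&p-1&p-1&p-1\end{pmatrix},\qquad
r'=\begin{pmatrix}0&p-2&p-1&p-1\\p&p-1&p&1\\1&0&0&0\end{pmatrix}.
$$
They have the same Hodge type $\bv$, and it is regular. Define $a,b,c\in\Q$ by
$$
p^4a=p^3-p^2+b,\qquad p^4b=p^3+1+c,\qquad p^4c=p^3+a,
$$
so that $0<a<c<b<1$. The arrays of the numbers $y_{i,0}$ are
$$
y=\begin{pmatrix}p+pa&p-1+\frac b{p^2}&p+\frac bp&b\\[2pt] pb&\frac{1+c}{p^2}&\frac{1+c}p&1+c\\[2pt] pc&p+\frac a{p^2}&p+\frac ap&p+a\end{pmatrix},
$$
$$
y'=\begin{pmatrix}pa&p-1+\frac b{p^2}&p+\frac bp&p+b\\[2pt] p+pb&p+\frac{1+c}{p^2}&p+\frac{1+c}p&1+c\\[2pt] pc&\frac a{p^2}&\frac ap&a\end{pmatrix}.
$$
To check this, note that subtracting the digit from an entry and multiplying by $p$ gives the next entry, cyclically.

Since $y-y'$ is integral, $r$ and $r'$ are expansions of one representation $V_\F=\Ind_{G_L}^{G_K}\overline\chi$. It is absolutely irreducible because the entries in the last column are distinct modulo $\Z$. In every column the entries are in the same order as the digits, so both expansions are reduced. By Theorem~\ref{main}, $V_r$ and $V_{r'}$ lie on different components of $R^\bv$. Restriction to an unramified extension of $K$ does not change the numbers $y_{i,0}$, so the two lifts lie on different components over every such extension.
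\end{example}

\begin{remark}
The range $[0,p]$ in Theorem~\ref{main} cannot be enlarged. For $K=\Q_p$ and $p$ odd, an irreducible representation with inertial characters $\omega_\theta^{-2}$ and $\omega_\theta^{-2p}$, where $\theta$ is an embedding of $\F_{p^2}$, is the reduction of a crystalline representation with weights $\{0,p+1\}$. This is due to Berger--Breuil \cite[3.2.1]{Ber}; see also the introduction of \cite{BGK}. It has no expansion of that type, because $\omega_\theta^{p+1}$ has niveau one.
\end{remark}

\end{document}
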